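\documentclass[10pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem*{MainThm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}\newcommand{\LL}{\mathbb{L}}
\newcommand{\h}{\mathfrak{h}}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cI}{\mathcal{I}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cS}{\mathcal{S}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\bi}{\mathbf{i}}\newcommand{\be}{\mathbf{e}}\newcommand{\bff}{\mathbf{f}}
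\newcommand{\bu}{\mathbf{u}}\newcommand{\bv}{\mathbf{v}}\newcommand{\bw}{\mathbf{w}}
\newcommand{\bt}{\boldsymbol{\tau}}
\newcommand{\sL}{\mathsf{L}}\newcommand{\sR}{\mathsf{R}}
\newcommand{\ox}{\otimes}\newcommand{\inv}{^{-1}}
\newcommand{\wt}{\operatorname{wt}}\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title{On the Clebsch--Gordan decomposition of positive representations of $\cU_{q\tilde q}(\fsl(n,\R))$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a closed formula, in terms of $q$-binomials, for the Clebsch--Gordan maps of all finite dimensional irreducible representations of $\cU_q(\fsl_n)$, with multiplicities labelled by a Littlewood--Richardson polytope. We prove that when the $q$-factorials in this formula are replaced by quantum dilogarithms, and the sums by integrals, it becomes a unitary transformation that decomposes the tensor product of two positive representations of $\cU_{q\tilde q}(\fsl(n,\R))$. This extends a theorem of Ip from $n=2$ to every $n$, and carries out in type $A$ the program he proposed for higher rank.
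\end{abstract}

{\small\textbf{Keywords.} Positive representations, Clebsch--Gordan coefficients, quantum dilogarithm, extremal projector}

\tableofcontents

\section{Introduction}
The \emph{positive representations} $\cP_\lambda$ of the modular double $\cU_{q\tilde q}(\fsl(n,\R))$ were constructed by Frenkel and Ip \cite{FI}, following the work of Ponsot and Teschner \cite{PT} in rank one. The Chevalley generators act by positive self-adjoint operators on $L^2(\R^N)$, where $N=n(n-1)/2$. In many respects these representations behave like the finite dimensional modules $V_\lambda$ of the compact quantum group $\cU_q(\fsl_n)$. In particular they are closed under tensor products, in the sense of direct integrals. This was proved in \cite{PT} for $n=2$, and by Schrader and Shapiro \cite{SS1,SS2} for all $n$, using cluster mutations and the $b$-Whittaker transform.

For $n=2$, Ip \cite{Ip1} showed that the analogy holds for the coefficients themselves. If the Clebsch--Gordan coefficients of $\cU_q(\fsl_2)$ are suitably normalized, and their $q$-factorials are replaced by the quantum dilogarithm $S_b$, the result is the kernel of the unitary decomposition of $\cP_\lambda\ox\cP_\mu$. In \cite[\S6]{Ip1} he conjectured that the compact coefficients have an explicit $q$-binomial expression in higher rank too, and proposed that the same substitution should again give a unitary intertwiner. The comparison of the two Clebsch--Gordan problems in higher rank is also among the open questions listed in \cite{SS1}. On the compact side, the extremal projector reduces the problem to a normal ordering \cite{To}, which has been carried out for $\fsl_3$ \cite{AST}, and the closely related inverse Shapovalov form is known in a Gelfand--Tsetlin basis \cite{Mu}. To our knowledge, no compact formula has been shown to yield a unitary transformation for any $n\geq3$.

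In this paper we find such a formula for every $n$. It has the shape
\begin{equation}\label{intro}
\cC=\bigoplus_\nu\pr_\nu\,\Theta_\nu\,W,\qquad
\Theta_\nu=\cI\inv\sum_{c\in\Z_{\geq0}^N}(-1)^{|c|}\,U^{[c]}\ox F^{\langle d(c)\rangle}.
\end{equation}
Here $W$ is a product of $N$ quantum exponentials, $U^{[c]}$ and $F^{\langle d\rangle}$ are products of $N$ divided powers of explicit difference operators, $d(c)$ is an affine function, and $\cI$ is the term $c=0$. Our main result is the following (Theorems \ref{compact} and \ref{split}).

\begin{MainThm}
Let $n\geq2$. For all dominant weights $\lambda,\mu$, formula \eqref{intro} decomposes $V_\lambda\ox V_\mu$ into irreducibles. Its coefficients are explicit finite sums of products of $q$-binomials and $q$-factorials, and its multiplicity labels are the integer points of a Littlewood--Richardson polytope. It is normalized so that a highest weight vector $v_\lambda\ox\phi+\cdots$ is sent to $v_\nu\ox\phi$. Now
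\begin{itemize}
\item[(1)] replace each $q$-factorial by the quantum dilogarithm $S_b$;
\item[(2)] replace the integer exponents and weights by imaginary ones, through the virtual highest weight;
\item[(3)] replace the sums by integrals, and the polytope by the set of labels whose weight $\nu$ lies in the Weyl chamber.
\end{itemize}
The resulting integral transformation is a unitary equivalence of representations of $\cU_{q\tilde q}(\fsl(n,\R))$,
\[
\cP_\lambda\ox\cP_\mu\ \simeq\ \int^\oplus_{\h_+}\cP_\gamma\ox L^2\big(\R^{(n-1)(n-2)/2}\big)\,d\gamma,
\]
where $d\gamma$ is Lebesgue measure on the Weyl chamber $\h_+$.
\end{MainThm}

The existence of some such equivalence is the theorem of \cite{SS1,SS2}. What is new here is the formula, and the fact that it solves both problems. On the compact side, $\Theta_\nu$ is a closed normally ordered form of the extremal projector. On the split side we prove a \emph{rotation identity} for it (Proposition \ref{rot}), which gives both unitarity and the intertwining property.

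Several ideas are borrowed. The operator $W$ is a form of the Borel decomposition of \cite{Ip2}. The sum over $c$ is modelled on Givental's integral, viewed as a pairing of two Whittaker vectors in Lusztig coordinates \cite{Gi,GKLO,KK}. The idea of reducing the spectral problem to the Coxeter--Toda chain by mutations comes from \cite{SS1}, and we use the Plancherel theorem of \cite{SS2} for that chain (Theorem \ref{SS}). We treat type $A$ only.

The paper is organized as follows. Section \ref{sec:prelim} sets up a notation common to the two cases. Section \ref{sec:findim} derives the compact formula. Section \ref{sec:pos} defines its split counterpart and treats the factor $W$. Section \ref{sec:tensor} proves unitarity and the intertwining property. Section \ref{sec:rem} comments on other types.

\section{Preliminaries}\label{sec:prelim}
\subsection{Quantum groups}
Let $\bi=\sqrt{-1}$. The simple roots are $\alpha_i=\epsilon_i-\epsilon_{i+1}$, the longest Weyl group element is $w_0$, and $\rho$ is the Weyl vector. For a weight $\gamma$ we put $\gamma_i=(\gamma,\alpha_i)$. The algebra $\cU_q(\fsl_n)$ has its usual generators, with the coproduct of \cite{Ip1}:
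\[
\Delta E_i=K_i\ox E_i+E_i\ox1,\qquad \Delta F_i=F_i\ox K_i\inv+1\ox F_i,\qquad \Delta K_i=K_i\ox K_i .
\]
We consider two cases, which differ in the group $\K$ of exponents.
\begin{itemize}
\item In the \emph{compact case}, $q^{1/2}$ is an indeterminate over $\mathbb C$ and $\K=\Z$.
\item In the \emph{split case}, $0<b<1$, $q^z=e^{\pi\bi b^2z}$ and $\K=\frac{\bi}{b}\R$. For $k=\bi t/b$, the measure $dk$ means $dt$.
\end{itemize}
In the split case $\h$ is the $\K$-span of the roots, and $\h_+=\{\gamma:-\bi\gamma_i>0\text{ for all }i\}$.

\subsection{Quantum factorials and quantum dilogarithms}
Put $Q=b+b\inv$ and $\sigma=Q/2b$, so that $q^\sigma=\bi q^{1/2}$. In the compact case $\sigma$ is a symbol with this property. Let $[k]=(q^k-q^{-k})/(q-q\inv)$, and define
\[
\{k\}!=\big(\bi(q-q\inv)\big)^k[k]!\quad\text{(compact)},\qquad \{k\}!=S_b(Q+bk)\quad\text{(split)},\qquad w^{(k)}=\frac{w^k}{\{k\}!}.
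\]
Both factorials satisfy $\{k\}!=\bi(q^k-q^{-k})\{k-1\}!$. In the compact case $w^{(k)}=0$ for $k<0$. Divided powers of the capital generators keep their usual meaning, $E^{(k)}=E^k/[k]!$.

We use the functions $S_b$ and $g=g_b$ of \cite[\S2.2]{Ip1}. For $k=\bi t/b$,
\begin{equation}\label{fact}
\frac1{\{k\}!}=\frac{h(t)}{t+\bi0},\qquad |\{k\}!|^2=4\sinh(\pi bt)\sinh(\pi b\inv t),
\end{equation}
where $h$ is smooth, and each of its derivatives is bounded by a polynomial times $e^{-\pi Q|t|/2}$. The term $\bi0$ fixes all our contours. For a positive operator $w$, the operator $g(w)$ is unitary, and by \cite{BT}
\begin{equation}\label{FT}
g(w)^{\pm1}=\int q^{\pm(k^2/2-\sigma k)}\,w^{(k)}\,dk .
\end{equation}
In particular $w$ is determined by the operators $g(rw)$, $r>0$. We put $g(0)=1$.

\subsection{Words and unitary transformations}
In the split case, a \emph{monomial} on $L^2(\R^D)$ is the exponential of a real affine combination of positions and momenta. In the compact case, monomials are invertible $q$-commuting operators. Define $\omega(u,v)$ by $u^kv^l=q^{\omega(u,v)kl}v^lu^k$ for $k,l\in\K$. A dot denotes the Weyl product, which is commutative and associative:
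\[
(u\cdot v)^k=q^{-\omega(u,v)k^2/2}u^kv^k,\qquad u/v=u\cdot v\inv .
\]
If $\omega(u,v)=2$ in the split case, then by \cite{BT,Wo}, with sums of operators understood as closures,
\begin{gather}
g(u)\inv v\,g(u)=u\cdot v+v,\qquad g(v)\,u\,g(v)\inv=u+u\cdot v,\label{conj}\\
g(u+v)=g(u)g(v),\qquad g(v)g(u)=g(u)\,g(u\cdot v)\,g(v).\label{pent}
\end{gather}
The last identity is the pentagon relation.

\begin{Def}
A \emph{word} $\bw$ is a finite sequence of monomials, called letters, each with a colour in $\{1,\dots,n-1\}$, such that $\omega(w,w')=(\alpha_i,\alpha_j)$ whenever $w$ of colour $i$ precedes $w'$ of colour $j$. Neighbouring letters of orthogonal colours may be exchanged freely. The sum of the letters of colour $i$ is denoted by $\bw_i$.
\end{Def}

The sums $\bw_i$ satisfy the quantum Serre relations; this is Feigin's homomorphism \cite{Be}. Let $w_1,\dots,w_m$ be the letters of colour $i$. In the split case, \eqref{conj} and \eqref{pent} give, for $r>0$,
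\begin{equation}\label{sum}
\bw_i=Yw_1Y\inv\ \text{ with }\ Y=g(w_2/w_1)\cdots g(w_m/w_1),\qquad g(r\bw_i)=g(rw_1)\cdots g(rw_m).
\end{equation}
If $\omega(r,w_j)$ does not depend on $j$, we write $r\cdot\bw_i$ for the sum of the $r\cdot w_j$. In both cases we have the $q$-binomial formula
\begin{equation}\label{binom}
\bw_i^k=\sum_{k_1+\dots+k_m=k}\frac{\{k\}!}{\{k_1\}!\cdots\{k_m\}!}\;q^{-\sum_{j<l}k_jk_l}\,w_1^{k_1}\cdots w_m^{k_m},
\end{equation}
with an integral in place of the sum in the split case \cite{BT}. In the compact case with $k<0$, it is a formal series over $k_2,\dots,k_m\geq0$, and $\{k\}!/\{k_1\}!$ is the finite product given by the functional equation.

\begin{Lem}\label{moves}
In the split case, let $w$ precede $w''$ in a word, both of colour $i$, and put $X=w''/w$. The map $T\mapsto g(X)\inv Tg(X)$ turns the sums of the word into the sums of the following word.
\begin{itemize}
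\item[(a)] If $w$ and $w''$ are neighbours, delete $w''$.
\item[(b)] If they are separated by a single letter $w'$ of colour $i\pm1$, replace $(w,w',w'')$ by $(w'\cdot X,w,w')$.
\end{itemize}
\end{Lem}
\begin{proof}
We have $\omega(w,X)=\omega(X,w')=2$, and $X$ commutes with all letters other than $w,w',w''$. Apply \eqref{conj}.
\end{proof}

For two words $\bw,\bw'$ that commute with each other, put
\begin{equation}\label{R}
\cR(\bw,\bw')=\prod_{w\in\bw}g\big(w\,\bw'_{\mathrm{col}(w)}\big)=\prod_{w'\in\bw'}g\big(\bw_{\mathrm{col}(w')}\,w'\big),
\end{equation}
where each product follows the order of the word. The two products agree by \eqref{sum}, because $ww'$ and $\tilde w\tilde w'$ commute when $w$ precedes $\tilde w$ and $w'$ follows $\tilde w'$.

\subsection{A quantum torus}
Let $\T$ be the quantum torus generated by $z_{ij}$, $1\leq j\leq i\leq n$, with $z_{ii}=1$, $\wt z_{ij}=\epsilon_i-\epsilon_j$ and
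\begin{equation}\label{omega}
\omega(z_{ij},z_{kl})=\delta_{ik}\operatorname{sgn}(j-l)+\delta_{jl}\operatorname{sgn}(i-k)+\delta_{il}-\delta_{jk}.
\end{equation}
We use the following two families of generators.
\begin{itemize}
\item $\tau_{ij}=z_{ij}/z_{i+1,j}$ for $j\leq i<n$. It has colour $i$ and weight $\alpha_i$. These are ordered by decreasing $j$, and then by increasing $i$.
\item $\tau'_{ji}=z_{ij}/z_{i,j+1}$ for $j<i\leq n$. It has colour $j$ and weight $-\alpha_j$. These are ordered by decreasing $i$, and then by increasing $j$.
\end{itemize}
By \eqref{omega}, both families are words. We call them $\bt$ and $\bt'$. They are related by
\begin{equation}\label{square}
\tau'_{i,i+1}=\tau_{ii}\inv,\qquad \tau_{ij}/\tau_{i,j+1}=\tau'_{ji}/\tau'_{j,i+1}=:X_{ij}\quad(j<i).
\end{equation}
Write $\tau^a$ for the Weyl ordered product of the $\tau_{ij}^{a_{ij}}$, and similarly $\tau'^d$. We identify $\tau^a$ with $a$, and put $a_{nj}=0$ and $d_{0i}=0$. The involution $\iota:\tau_{ij}\mapsto\tau_{i,i+1-j}$ reverses the word $\bt$. Hence it is an anti-automorphism of $\T$ that fixes each sum $\bt_i$, and $\iota X_{ij}=X_{i,i-j}\inv$.

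For a monomial $m$ of weight $\pm\alpha_i$, put $\ell_m(a)=\frac12\omega(m,\tau^a)+\frac12(\alpha_i,\wt a)$. For $m=\tau_{ij}$ and $m=\tau'_{ji}$, formula \eqref{omega} gives
\begin{equation}\label{ell}
\ell_{ij}(a)=a_{ij}-a_{i+1,j}+\sum_{l<j}(2a_{il}-a_{i-1,l}-a_{i+1,l}),\qquad \ell'_{ji}(a)=a_{i-1,j}-a_{i,j+1}.
\end{equation}
For a weight $\gamma$, let $\delta_\gamma$ be the Weyl ordered product of the $z_{ij}^{\gamma_{i-j}}$, $i>j$. Again by \eqref{omega},
\begin{equation}\label{delta}
\wt\delta_\gamma=w_0\gamma-\gamma,\qquad\omega(\delta_\gamma,m)=(\gamma+w_0\gamma,\wt m)\quad\text{for every monomial }m.
\end{equation}
The equation $\tau^c\cdot\tau'^d=\delta_\gamma$ reads $c_{ij}-c_{i-1,j}+d_{ji}-d_{j-1,i}=\gamma_{i-j}$. Its solution $d=d(c,\gamma)$ is
\begin{equation}\label{d}
d_{ji}=\sum_{l\leq j}(\gamma_{i-l}+c_{i-1,l}-c_{il}).
\end{equation}
The entries of $d(0,\gamma)$ are the numbers $(\gamma,\alpha)$, where $\alpha$ runs over the positive roots. For operators $T_1,\dots,T_{n-1}$ put
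\[
T^{[a]}=\prod_{j=1}^{n-1}T_{n-1}^{(a_{n-1,j})}\cdots T_j^{(a_{jj})},\qquad
T^{\langle d\rangle}=\prod_{i=n}^{2}T_1^{(d_{1i})}\cdots T_{i-1}^{(d_{i-1,i})}.
\]
The first product follows $\bt$ backwards, and the second follows $\bt'$.

Regard functions of $a\in\K^N$ as combinations of the $\tau^a$. Let $L(m)$ and $R(m)$ be left and right multiplication by $m$, and put $\kappa_i=q^{(\alpha_i,\wt a)/2}$ and $J\tau^a=\tau^{\iota a}$. For $m$ of weight $\pm\alpha_i$ put $\sL(m)=\kappa_i\cdot L(m)$ and $\sR(m)=\kappa_i\inv\cdot R(m)$. Explicitly,
\[
\sL(m)\tau^a=q^{\ell_m(a+m/2)}\tau^{a+m},\qquad \sR(m)\tau^a=q^{-\ell_m(a+m/2)}\tau^{a+m}.
\]
For a weight $\lambda$ we obtain three words of length $2N$:
\begin{equation}\label{words}
\begin{aligned}
\bff&=\big(q^{-\lambda_i}\sL(\tau_{ij})\text{ in order, then }q^{\lambda_i}\sR(\tau_{ij})\text{ in reverse order}\big),\\
\be&=\big(\sR(\tau'_{ji})\text{ in reverse order, then }\sL(\tau'_{ji})\text{ in order}\big),\\
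\bu&=J\be J.
\end{aligned}
\end{equation}
We also put $K_i=q^{\lambda_i}\kappa_i^{-2}$.

\section{Finite dimensional representations of $\cU_q(\fsl_n)$}\label{sec:findim}
\subsection{The modules $V_\lambda$}
The \emph{virtual highest weight substitution} is
\begin{equation}\label{virtual}
a\mapsto a+\sigma a^\circ\ \text{ with }a^\circ_{ij}=n-i,\qquad\lambda\mapsto\lambda+2\sigma\rho .
\end{equation}
Let $\LL$ be the span of the vectors $\ket a=\tau^{a+\sigma a^\circ}$, $a\in\Z^N$. We have $\ell_{ij}(a^\circ)=\ell'_{ji}(a^\circ)=1$ and $\wt a^\circ=2\rho$. So after \eqref{virtual} the sums $\be_i,\bff_i,\bu_i$ become $\bi(q-q\inv)$ times the operators
\[
E_j\ket a=\sum_{i>j}[\ell'_{ji}(a)]\,\ket{a+\tau'_{ji}},\qquad F_i\ket a=\sum_{j\leq i}[\lambda_i-\ell_{ij}(a)]\,\ket{a+\tau_{ij}},\qquad U_j=JE_jJ,
\]
and $K_i\ket a=q^{(\lambda-\wt a)_i}\ket a$. For $n=3$ these are the difference operators of \cite[\S6]{Ip1}. Note that $\be_i^{(k)}=E_i^{(k)}$, and similarly for $\bff_i$ and $\bu_i$.

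\begin{Lem}\label{serre}
In $\cU_q(\fsl_n)$, for every $d\in\Z^N$,
\[
F^{\langle d\rangle}F_i=\sum_{j\leq i}[d_{j,i+1}-d_{j-1,i}+1]\,F^{\langle d+\varepsilon^{ij}\rangle}.
\]
Here $\varepsilon^{ij}$ adds $1$ to $d_{l,i+1}$ for $j\leq l\leq i$, and subtracts $1$ from $d_{li}$ for $j\leq l<i$.
\end{Lem}
\begin{proof}
The Serre relations give, for all integers $p$ and $r$,
\[
F_l^{(p)}F_{l-1}^{(r)}F_l=[p-r+1]F_l^{(p+1)}F_{l-1}^{(r)}+F_{l-1}F_l^{(p+1)}F_{l-1}^{(r-1)}.
\]
The factors of $F^{\langle d\rangle}$ with second index less than $i$ commute with $F_i$. Those with second index $i+1$ or $i$ can be arranged as $F_1^{(d_{1,i+1})}\prod_{l=2}^iF_l^{(d_{l,i+1})}F_{l-1}^{(d_{l-1,i})}$. Apply the identity for $l=i,\dots,2$, and finish with $F_1^{(p)}F_1=[p+1]F_1^{(p+1)}$.
\end{proof}

\begin{Lem}\label{Phi}
For a finite dimensional module $V$, define $\Phi:V\to\LL\ox V$ by $\Phi x=\sum_a\ket a\ox E^{[a]}x$. Then
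\[
\Phi E_j=(E_j\ox1)\Phi,\qquad(1\ox E_j)\Phi=(U_j\ox1)\Phi .
\]
If $v_\lambda^*$ is the coefficient of the highest weight vector $v_\lambda\in V_\lambda$, then $(1\ox v_\lambda^*)\Phi$ embeds $V_\lambda$ in $\LL$, compatibly with $E_i$, $F_i$ and $K_i$.
\end{Lem}
\begin{proof}
After the relabelling $i\mapsto n-i$, Lemma \ref{serre} becomes $E^{[a]}E_j=\sum_i[\ell'_{ji}(a)+1]E^{[a-\tau'_{ji}]}$. This is the first identity. Reversing all products sends $E^{[a]}$ to $E^{[\iota a]}$, which gives the second.

On a vector with $K_i=q^p$ we have
\begin{equation}\label{EF}
[E_i^{(k)},F_i]=[p+k-1]E_i^{(k-1)}.
\end{equation}
Since $v_\lambda^*F_i=0$, this gives $v^*_\lambda E^{[a]}F_i=\sum_j[\lambda_i-\ell_{ij}(a-\tau_{ij})]\,v_\lambda^*E^{[a-\tau_{ij}]}$. So the map intertwines $F_i$. It sends $v_\lambda$ to $\ket0$, and it is injective because $V_\lambda$ is irreducible.
\end{proof}

From now on we regard $V_\lambda$ as a subspace of $\LL$.

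\subsection{The extremal projector}
Let $\cU^\pm_\beta$ be the parts of degree $\beta$ of the subalgebras generated by the $E_i$ and by the $F_i$. Put $|c|=\sum c_{ij}$.

\begin{Prop}\label{proj}
Let $\nu$ be dominant, and put $\gamma=\nu+\rho$ and $\cI=F^{\langle d(0,\gamma)\rangle}$. For each $\beta$ there is a unique $p_\beta\in\cU^-_\beta\ox\cU^+_\beta$ such that
\[
(\cI\ox1)\,p_\beta=\sum_{\wt c=\beta}(-1)^{|c|}F^{\langle d(c,\gamma)\rangle}\ox E^{[\iota c]}.
\]
Let $p$ be the sum of the $p_\beta$, with the two tensor factors multiplied together. On the weight space $V[\nu]$ of any finite dimensional module, $p$ is the projection onto the highest weight vectors along $\sum_iF_iV$.
\end{Prop}
\begin{proof}
Call the right hand side $P_\beta$. Define $\partial_i:\cU^+_{\beta+\alpha_i}\to\cU^+_\beta$ by requiring $[X,F_i]=\partial_iX$ on vectors of weight $\nu+\alpha_i$. The product $E^{[\iota c]}$ follows the order of $\bt$. So by \eqref{EF},
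\[
\partial_iE^{[\iota c]}=\sum_j\big[\gamma_i+1+\ell_{ij}(c-\tau_{ij})\big]\,E^{[\iota(c-\tau_{ij})]}.
\]
By \eqref{d}, we have $d(c+\tau_{ij},\gamma)=d(c,\gamma)+\varepsilon^{ij}$ and $d_{j,i+1}-d_{j-1,i}=\gamma_i+\ell_{ij}(c)$. Lemma \ref{serre} therefore gives
\begin{equation}\label{rec}
P_\beta\,(F_i\ox1)+(1\ox\partial_i)P_{\beta+\alpha_i}=0 .
\end{equation}

The maps $\partial_i$ have no common kernel on $\cU^+_\beta$ when $\beta\neq0$. Indeed, the transpose of an element of the kernel gives a singular vector of weight $\nu$ in the Verma module of highest weight $\nu+\beta$. The quantum Casimir operator excludes this, because $|\nu+\beta+\rho|>|\nu+\rho|$.

Thus \eqref{rec} expresses $P_\beta$ through the $P_{\beta-\alpha_i}(F_i\ox1)$, by linear maps acting on the second factor only. Since $P_0=\cI\ox1$, induction shows that every $P_\beta$ is left divisible by $\cI$. As $\cU^-$ is a domain, the quotients $p_\beta$ are unique and satisfy \eqref{rec}. Hence $pF_i=0$ on vectors of weight $\nu+\alpha_i$. Finally $p_0=1$, so $p$ fixes highest weight vectors.
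\end{proof}

\subsection{Clebsch--Gordan coefficients}\label{sec:CG}
Fix dominant weights $\lambda$ and $\mu$. For dominant $\nu$, define on $\LL\ox V_\mu$
\begin{align}
W\big(\ket a\ox y\big)&=\sum_{k}q^{\sum k_{ij}(\lambda_i-\ell_{ij}(a))}\,\ket{a+k}\ox E^{[k]}y,\label{Wc}\\
\Theta_\nu&=(1\ox\cI)\inv\sum_c(-1)^{|c|}\,U^{[c]}\ox F^{\langle d(c,\nu+\rho)\rangle}.\label{Tc}
\end{align}
The division by $\cI$ is carried out for each value of $\wt c$ as in Proposition \ref{proj}, before acting on vectors. Let $\pr_\nu$ keep the terms $\ket a\ox\ket{a'}$ with $\lambda+\mu-\wt a'=\nu$. Put
\begin{gather*}
M^\nu=\{\phi\in V_\mu[\nu-\lambda]:E_i^{\lambda_i+1}\phi=0\text{ for all }i\},\\
\mathrm{LR}=\{a\in\Z^N:\ a_{ij}\geq a_{i+1,j},\quad\ell_{ij}(a)\leq\mu_i,\quad\ell'_{ji}(a)\leq\lambda_j\ \text{ for all }i,j\}.
\end{gather*}

\begin{Thm}\label{compact}
The map $\cC=\bigoplus_\nu\pr_\nu\Theta_\nu W$ is an isomorphism of modules
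\[
V_\lambda\ox V_\mu\longrightarrow\bigoplus_\nu V_\nu\ox M^\nu .
\]
It sends a highest weight vector $v_\lambda\ox\phi+\cdots$ of weight $\nu$ to $v_\nu\ox\phi$. The coefficients of the $\ket{a'}$ with $a'\in\mathrm{LR}$ and $\wt a'=\lambda+\mu-\nu$ form a basis of the dual of $M^\nu$.
\end{Thm}
\begin{proof}
Let $\Phi$ be the map of Lemma \ref{Phi} for $V=V_\lambda\ox V_\mu$. In $\Delta E^{[a]}$, expand each factor by
\[
\Delta E_i^{(l)}=\sum_{k+k'=l}q^{-kk'}K_i^kE_i^{(k')}\ox E_i^{(k)},
\]
and move the $K_i$ to the left. Comparing with \eqref{Wc} gives $Wx=(1\ox v_\lambda^*\ox1)\Phi x$.

By Lemma \ref{Phi}, the action of $U^{[c]}$ on $\Phi x$ equals that of $\Delta E^{[\iota c]}$. Also $(v_\lambda^*\ox1)\Delta F_i=F_i(v_\lambda^*\ox1)$. So Proposition \ref{proj} gives
\[
\pr_\nu\Theta_\nu Wx=\sum_a\ket a\ox(v_\lambda^*\ox1)\,p\,\big(\Delta E^{[a]}x\big)_\nu,
\]
where the subscript denotes the component of weight $\nu$. This vanishes on every summand of $V$ that is not isomorphic to $V_\nu$. On a copy of $V_\nu$ with highest weight vector $w$, it is the embedding of Lemma \ref{Phi} tensored with $(v_\lambda^*\ox1)w$. The map $w\mapsto(v_\lambda^*\ox1)w$ is a bijection from the highest weight vectors of weight $\nu$ onto $M^\nu$ (see \cite{PRV} and \cite[\S3]{BZ}). This proves the first two claims.

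For the last claim we use the string parametrization \cite[\S\S2--3]{BZ}, \cite{Li}. The string datum of an element $\phi$ of the dual canonical basis of $V_\mu$ is the lexicographically largest $a$ with $v_\mu^*E^{[a]}\phi\neq0$. The basis elements lying in $M^\nu$ form a basis of $M^\nu$. Their string data are distinct, and they are exactly the points of $\mathrm{LR}$ of weight $\lambda+\mu-\nu$. The coefficient of $\ket a$ in $\phi$ is $v_\mu^*E^{[a]}\phi$, so the matrix of these coefficients is triangular with nonzero diagonal.
\end{proof}

The matrix coefficients of $\cC$ are read off as follows. Treat the letters of \eqref{words} as independent $q$-commuting variables, and expand every power in \eqref{Wc} and \eqref{Tc} by \eqref{binom}, including the negative powers in $\cI\inv$. The latter are power series in ratios of letters, so each monomial receives finitely many contributions. By Proposition \ref{proj}, only monomials with nonnegative exponents survive. A letter acts on $\ket a$ by a shift, times $\pm\bi$ and a power of $q$. For an input $\ket a\ox\ket{a'}$, the sum \eqref{Wc} may be cut off at $\wt k\leq\wt a'$ without changing its value on $V_\mu$. Hence each coefficient is an explicit finite sum of products of $q$-binomials and $q$-factorials, and no denominator vanishes. This proves the $q$-binomial conjecture of \cite[\S6]{Ip1} in type $A$, for the coefficients of the projections.

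\begin{Ex}
For $n=2$ we have $U=E$. If $\nu=\lambda+\mu-2l'$ and $l+l'=a+a'$, the coefficient of $\ket l\ox\ket{l'}$ in $\cC(\ket a\ox\ket{a'})$ is
\[
\sum_c(-1)^cq^{(l+c-a)(\lambda-a)}\qb{a'}{l'-c}\qb{l+c}{c}\qb{\mu-l'+c}{c}\qb{\nu+1+c}{c}\inv .
\]
For $n=3$ and $\gamma=\nu+\rho$, the sum in \eqref{Tc} is
\[
\sum_{x,y,z\geq0}(-1)^{x+y+z}\,U_2^{(x)}U_1^{(y)}U_2^{(z)}\ox F_1^{(\gamma_2+x)}F_2^{(\gamma_1+\gamma_2+x+z)}F_1^{(\gamma_1+y-x)} .
\]
\end{Ex}

\begin{Rem}\label{sign}
The recursion \eqref{rec} depends on $\nu$ only through the numbers $[\gamma_i+1+\ell_{ij}(c)]$. Since $q^{2\sigma}=-q$, replacing $\gamma=\nu+\rho$ by the virtual weight $\nu+2\sigma\rho$ changes the sign of each of them. This has the same effect as the factor $(-1)^{|c|}$. So that factor is absorbed by \eqref{virtual}.
\end{Rem}

\section{Positive representations $\cP_\lambda$ of $\cU_{q\tilde q}(\fsl(n,\R))$}\label{sec:pos}
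\subsection{Definitions}
From now on we are in the split case. For $\lambda\in\h$, the sums $\be_i,\bff_i$ of \eqref{words} and the operators $K_i$ are positive self-adjoint operators on $L^2(\K^N)$. Up to a linear change of variables, this is the positive representation $\cP_\lambda$ of \cite{FI,Ip3}, with the generators $E_i,F_i$ multiplied by $2\sin\pi b^2$. The generators of the modular dual algebra are the powers of these with exponent $1/b^2$. So a unitary operator that intertwines $\be_i,\bff_i,K_i$ intertwines the whole modular double.

On $\cP_\lambda\ox\cP_\mu$, the operators $\Delta\be_i$ and $\Delta\bff_i$ are the sums of the words $(K\ox\be,\ \be\ox1)$ and $(\bff\ox K\inv,\ 1\ox\bff)$. Here a letter of colour $i$ is tensored with $K_i^{\pm1}$.

\subsection{The integral transformation}
Let $\lambda,\mu\in\h$. We apply rules (1)--(3) to \eqref{Wc} and \eqref{Tc}, undoing \eqref{virtual} and using Remark \ref{sign}. This gives
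\begin{gather}
W(\tau^a\ox y)=\int q^{\sum k_{ij}(\lambda_i-\sigma-\ell_{ij}(a))}\,\tau^{a+k}\ox\be^{[k]}y\;dk,\label{Ws}\\
\Theta_\gamma=(1\ox\cI_\gamma)\inv\cG_\gamma,\qquad \cG_\gamma=\int\bu^{[c]}\ox\bff^{\langle d(c,\gamma)\rangle}\,dc,\qquad\cI_\gamma=\bff^{\langle d(0,\gamma)\rangle}.\label{Ts}
\end{gather}
Inserting \eqref{binom} gives a kernel built from $S_b$ in the same way as in Section \ref{sec:CG}. By \eqref{FT}, the integral \eqref{Ws} is the unitary operator
\begin{equation}\label{W}
W=\cR(\bw\ox1,\ 1\ox\be),\qquad \bw=\big(q^{\lambda_i}\sR(\tau_{ij})\text{ in reverse order}\big).
\end{equation}
We will see in Lemma \ref{adm} that $\cG_\gamma$ is well defined on Schwartz functions. For $a'\in\K^N$ put $\gamma(a')=\lambda+\mu-\wt a'$, and let $\mathcal D=\{a':\gamma(a')\in\h_+\}$.

\begin{Thm}\label{split}
The transformation
\[
(\cC\psi)(a,a')=\big(\Theta_{\gamma(a')}W\psi\big)(a,a'),\qquad a\in\K^N,\ a'\in\mathcal D,
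\]
extends from Schwartz functions to a unitary operator $\cP_\lambda\ox\cP_\mu\to L^2(\K^N\times\mathcal D)$, for Lebesgue measure. It carries $\Delta\be_i,\Delta\bff_i,\Delta K_i$ to the operators $\be_i,\bff_i,K_i$ of $\cP_{\gamma(a')}$, acting in the variable $a$.
\end{Thm}

The fibres of $a'\mapsto\gamma(a')$ have dimension $(n-1)(n-2)/2$, so this is the second half of the Main Theorem. It is proved in Section \ref{sec:tensor}. We first treat $W$.

\subsection{The Borel part}
\begin{Lem}\label{chart}
Let $\boldsymbol\eta$ be a word that is indexed, coloured and ordered like $\bt'$. Fix $i$, and let $(\zeta_i,\dots,\zeta_1)$ be a word of one colour such that $\zeta_l/\zeta_{l+1}=\eta_{li}/\eta_{l,i+1}=:X_l$ for $l<i$. Put $V=g(X_1)\cdots g(X_{i-1})$. Then $T\mapsto V\inv TV$ turns $\zeta_i+\dots+\zeta_1$ into $\zeta_i$, and turns the sums of $\boldsymbol\eta$ into the sums of a word with last letter $\eta_{i,i+1}$.
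\end{Lem}
\begin{proof}
Put $p_l=\eta_{l,i+1}$ and $r_l=\eta_{li}$. These letters form a segment $p_1,p_2,r_1,p_3,r_2,\dots,p_i,r_{i-1}$ of the word, and all later letters have colour less than $i-1$. By Lemma \ref{moves}, the $l$-th conjugation deletes $\zeta_l$ and replaces $(p_l,p_{l+1},r_l)$ by $(p_{l+1}\cdot X_l,p_l,p_{l+1})$. At the end $p_i$ closes the segment, and it can be moved past all later letters.
\end{proof}

By \eqref{square} and $\iota X_{ij}=X_{i,i-j}\inv$, the lemma applies in the following two situations.
\begin{itemize}
\item[(I)] Take $\zeta_l=\tau_{il}$ and $\boldsymbol\eta=\bt'$. Then $\bt_i$ becomes $\tau_{ii}$, and $\bt'$ becomes a word with last letter $\tau_{ii}\inv$.
\item[(II)] Take $j=n-i$, $\zeta_l=\tau'_{j,j+l}$ and $\eta_{lk}=\iota\tau'_{l,n+1+l-k}$, so that $\boldsymbol\eta$ is the word $\iota\bt'$ read backwards. Then $\bt'_j$ becomes $\tau'_{jn}$, and $\boldsymbol\eta$ becomes a word with last letter $\iota\tau'_{n-j,n}$.
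\end{itemize}
The map $\phi\mapsto V\inv\phi V$ is a unitary operator on $L^2(\K^N)$. It is a product of dilogarithms of monomials, and it commutes with the $\kappa_i$. It performs these changes on left and right multiplications at once. We call the results \emph{charts} (I) and (II).

\begin{Lem}\label{borel}
Put $H_i=q^{\lambda_i}(1\ox K_i)$. Then $W$ commutes with $\Delta K_i$, and
\[
W\Delta\be_iW\inv=\be_i\ox1,\qquad W\Delta\bff_iW\inv=H_i\inv\big(\sL(\bt_i)\ox1\big)+1\ox\bff_i+H_i\big(\sR(\bt_i)\ox1\big).
\]
The letters in the last sum form a word in the order written.
\end{Lem}
\begin{proof}
The first claim holds because each factor of $W$ has total weight zero.

On one representation $\cP_\lambda$, put $A_i=q^{-\lambda_i}\sL(\bt_i)$ and $C_i=q^{\lambda_i}\sR(\bt_i)$, so that $\bff_i=A_i+C_i$. In chart (I) both are monomials, and $\be$ becomes a word with first letter $K_i/C_i$ and last letter $K_i\inv/A_i$. For every other letter $\eta$ of the transformed word $\bt'$, of colour $l$, we have $\omega(\tau_{ii},\eta)=\omega(\eta,\tau_{ii}\inv)=(\alpha_i,\alpha_l)$. It follows that $C_i$ commutes with all letters of $\be$ except the first, and $A_i$ with all except the last. The exceptional pairs have $\omega(C_i,K_i/C_i)=\omega(K_i\inv/A_i,A_i)=2$. So for $r,s>0$, the pentagon relation gives
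\begin{equation}\label{H1}
\begin{aligned}
g(r\be_l)\,g(sC_i)&=g(sC_i)\,g(\delta_{il}rsK_i)\,g(r\be_l),\\
g(sA_i)\,g(r\be_l)&=g(r\be_l)\,g(\delta_{il}rsK_i\inv)\,g(sA_i).
\end{aligned}
\end{equation}
Combining the two identities, we get
\begin{equation}\label{H2}
g(r\be_l)\,g(\delta_{il}rsK_i\inv)\,g(s\bff_i)=g(s\bff_i)\,g(\delta_{il}rsK_i)\,g(r\be_l).
\end{equation}
By the spectral theorem, $r$ or $s$ may also be a positive operator on another tensor factor.

Write $W$ as the product of the $g(C_l\ox e)$ over the letters $e$ of $\be$, where $l$ is the colour of $e$. Move $g(r\be_i\ox1)$ through this product by \eqref{H1}. Each new factor $g(rK_i\ox e)$ commutes with the later factors of $W$. Hence
\[
g(r\be_i\ox1)\,W=W\,g(rK_i\ox\be_i)\,g(r\be_i\ox1)=W\,g(r\Delta\be_i).
\]
Next write $W$ as the product of the $g(w\ox\be_l)$ over the letters $w$ of $\bw$. If $w$ precedes $w'$, of colours $i$ and $l$, then $w\ox K_i\inv$ commutes with $w'\ox\be_l$, and $w\ox\be_i$ commutes with $w'\ox K_l$. So \eqref{H2} gives
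\[
W\,g(sC_i\ox K_i\inv)\,g(s\ox\bff_i)=g(s\ox\bff_i)\,g(sC_i\ox K_i)\,W.
\]
Since $A_i\ox K_i\inv$ commutes with $W$, the formula for $\Delta\bff_i$ follows.
\end{proof}

\begin{Lem}\label{comm}
The operators $\be_j$ and $\bu_l$ strongly commute, for all $j$ and $l$.
\end{Lem}
\begin{proof}
In chart (II) we have $\be_j=\sR(\zeta)+\sL(\zeta)$ with $\zeta=\tau'_{jn}$. The first half of $\bu$ consists of letters $\kappa_l\inv\cdot L(\eta)$, which commute with $\sR(\zeta)$. The second half consists of letters $\kappa_l\cdot R(\eta)$, which commute with $\sL(\zeta)$. The two middle letters are $J\sR(\tau'_{n-j,n})J$ and $J\sL(\tau'_{n-j,n})J$. By \eqref{ell}, their ratio is
\[
X=q^{2a_{n-1,j}}=\sL(\zeta)/\sR(\zeta).
\]
Conjugation by $g(X)$ therefore turns $\be_j$ into $\sR(\zeta)$, and deletes the second middle letter of $\bu$. The remaining letters of the second half commute with $X$ and with $\sL(\zeta)$, hence with $\sR(\zeta)$.
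\end{proof}

\section{Tensor product decomposition of $\cP_\lambda\ox\cP_\mu$}\label{sec:tensor}
The operator $\cG_\gamma$ makes sense for any two commuting words. We prove unitarity in that generality, by induction on the words.

\begin{Def}
A \emph{system} on $\cH=L^2(\R^D)$ consists of two words $\bu,\bv$, each containing every colour, and commuting monomials $\bar H_i,H_i$ for $1\leq i<n$. We require that $\bu$ and the $\bar H_i$ commute with $\bv$ and the $H_i$, and that
\[
\omega(\bar H_i,u)=\omega(H_i,v)=-(\alpha_i,\alpha_l)
\]
for all letters $u\in\bu$ and $v\in\bv$ of colour $l$.
\end{Def}

Choose linear canonical coordinates in which $\bar H_i=q^{\bar\xi_i}$ and $H_i=q^{\xi_i}$ are multiplication operators. Then elements of $\cH$ are functions $\psi(\bar\xi,\xi)$ on $\h\times\h$, with values in a Hilbert space $\cH_0$. Let $\cS$ be the Schwartz space. For $\gamma\in\h$ and $\psi\in\cS$ put
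\[
\cG_\gamma=\int\bu^{[c]}\,\bv^{\langle d(c,\gamma)\rangle}\,dc,\qquad(\cF\psi)(\gamma)=(\cG_\gamma\psi)(\gamma,w_0\gamma).
\]
By \eqref{delta}, the integrand lowers $\bar\xi$ by $\wt c$ and lowers $\xi$ by $\wt c+\gamma-w_0\gamma$. So $\cF\psi$ depends only on the restriction $\psi^\Delta(\xi)=\psi(\xi,\xi)$.

\subsection{The rotation identity}
The function $x\mapsto g(e^{2\pi bx})$ has derivatives of polynomial growth. So the dilogarithm of a monomial preserves $\cS$ and its dual. If $w$ is the sum of a word of one colour and $\psi\in\cS$, it follows from \eqref{sum} that $k\mapsto w^k\psi$ is a smooth function with values in $\cS$, and that all its derivatives have polynomial growth.

Let $\T$ act by left multiplication on an auxiliary copy of $L^2(\K^N)$. The element $1\in\T$ is the delta function at $a=0$.

\begin{Lem}\label{adm}
Let $Z$ be a finite product of factors $g(\tau_{ij}\ox w)\inv$ and $g(\tau'_{ji}\ox w)$, in which every $\tau_{ij}$ and every $\tau'_{ji}$ occurs, and each $w$ is the sum of a word of one colour on $\cH$. For $\psi\in\cS$, the distribution $Z(1\ox\psi)$ is a continuous function $m\mapsto Z[m]\psi$ with values in $\cS$. It is computed by inserting \eqref{FT} in each factor, and integrating over the affine space on which the auxiliary letters multiply to a multiple of the monomial $m$. Likewise, $\cG_\gamma\psi$ is a well defined continuous function of $\gamma$ with values in $\cS$.
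\end{Lem}
\begin{proof}
Let $k_r=\bi t_r/b$, $1\leq r\leq M$, be the variables introduced by \eqref{FT}. The product of the real exponentials $q^{\mp\sigma k_r}$ depends only on $\wt m$. By \eqref{fact}, the rest of the integrand is $\prod(t_r+\bi0)\inv$ times a smooth $\cS$-valued function, all of whose derivatives decay exponentially.

For $j\leq i<n$, the Weyl product of $\tau_{jj},\dots,\tau_{ij},\tau'_{j,i+1},\dots,\tau'_{i,i+1}$ is $1$. Adding these relations, we find a vector $\theta$ with all $\theta_r>0$ that is tangent to the affine spaces. Put $f(t)=\prod t_r\inv$. Taylor's formula gives
\[
f(t+\bi0\theta)=\sum_{j\leq M}\frac{(-\bi\partial_\theta)^j}{j!}f(t+\bi\theta)+\frac{(-\bi\partial_\theta)^{M+1}}{M!}\int_0^1\epsilon^Mf(t+\bi\epsilon\theta)\,d\epsilon .
\]
So $\prod(t_r+\bi0)\inv$ is a finite sum of $\theta$-derivatives of bounded continuous functions. After integration by parts along $\theta$, the integral over each affine space converges absolutely in $\cS$, and it depends continuously on $m$. The same argument applies to $\cG_\gamma$, with $m=\delta_\gamma$.

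To identify this function with $Z(1\ox\psi)$, insert factors $e^{-\epsilon t_r^2}$ and pair with a test function of compact support in $m$. For $\epsilon>0$, Fubini's theorem applies. As $\epsilon\to0$, the regularized dilogarithms converge strongly on the Schwartz space, and the integrals converge by dominated convergence.
\end{proof}

In particular, $Z[m]$ depends only on the operator $Z$, and not on the way it is written as such a product. Let $\cE_\gamma$ denote restriction to $\xi=w_0\gamma$. Let $H\bu$ be the word obtained from $\bu$ by multiplying each letter of colour $i$ by $H_i$.

\begin{Lem}\label{trace}
Let $Z=\cR(\bt,H\bu)\inv\cR(\bt',\bv)$. Then $\cE_\gamma Z[\delta_\gamma]=\varkappa(\gamma)\,\cE_\gamma\cG_\gamma$, where $\varkappa(\gamma)\neq0$ is a scalar that does not depend on the system.
\end{Lem}
\begin{proof}
Put $\beta=\wt\tau^c$ and $\beta'=-\wt\tau'^d$. By \eqref{FT} and the commutation relations of a word, the integrands of the two factors of $Z$ are
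\[
q^{-(\beta,\beta)/4+\sigma|c|}\,\tau^c\ox(H\bu)^{[c]}\qquad\text{and}\qquad q^{(\beta',\beta')/4-\sigma|d|}\,\tau'^d\ox\bv^{\langle d\rangle}.
\]
For $d=d(c,\gamma)$, \eqref{delta} gives $\beta'=\beta+\gamma-w_0\gamma$ and $\tau^c\tau'^d=q^{-(\gamma+w_0\gamma,\beta)/2}\delta_\gamma$. The total power of $q$ is therefore $\varkappa(\gamma)q^{-(w_0\gamma,\beta)}$, with $\varkappa(\gamma)$ independent of $c$. After applying $\cE_\gamma$, the operators $H_i$ contribute $q^{(w_0\gamma,\beta)}$.
\end{proof}

\begin{Prop}[Rotation identity]\label{rot}
Suppose that the first word of a system is $(t,\bu)$, where $t$ has colour $i$. Put $t'=t\cdot\bar H_i^2$. Replacing $(t,\bu)$ by $(\bu,t')$ gives another system, and for all $\gamma\in\h$,
\[
\cF_{(\bu,t')}=\cF_{(t,\bu)}\circ g(H_it\cdot\bv_i).
\]
\end{Prop}
\begin{proof}
The first claim follows from the definitions. Put $r=H_it$, $\cR=\cR(\bt,H\bu)$ and $\cR'=\cR(\bt',\bv)$. We claim that
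\begin{equation}\label{heis}
g(\bt_i\ox r)\,\cR'=\cR'\,g(r\cdot\bv_i)\,g(\bt_i\ox r).
\end{equation}
By \eqref{R}, $\cR'$ depends on $\bt'$ only through its sums. So by (I) we may replace $\bt_i$ by $\tau_{ii}$, and $\bt'$ by a word with last letter $\tau_{ii}\inv$. For every other letter $\eta$, of colour $l$, we have $\omega(\tau_{ii},\eta)=(\alpha_i,\alpha_l)=-\omega(r,\bv_l)$. So $\tau_{ii}\ox r$ commutes with all factors of $\cR'$ except the last one, $g(\tau_{ii}\inv\ox\bv_i)$. Since $\omega(\tau_{ii}\inv\ox\bv_i,\ \tau_{ii}\ox r)=2$, the claim is the pentagon relation.

Lemma \ref{adm} applies to each of the products
\[
Z_1=\cR\inv g(\bt_i\ox r)\inv\cR',\qquad Z_2=\cR\inv\cR'\,g(\bt_i\ox r)\inv,\qquad Z_3=g(\bt_i\ox H_it')\inv\cR\inv\cR'.
\]
By \eqref{R}, $Z_1$ and $Z_3$ are the operators of Lemma \ref{trace} for the words $(t,\bu)$ and $(\bu,t')$. By \eqref{heis}, $Z_1\,g(r\cdot\bv_i)=Z_2$. It remains to show that $Z_2[\delta_\gamma]\psi$ and $Z_3[\delta_\gamma]\psi$ agree at $\bar\xi=\gamma$.

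We compare the integrands. Up to a scalar, a term of $g(\bt_i\ox r)\inv$ is $m\ox r^k$ with $\wt m=k\alpha_i$. It is paired with terms $m'\ox B$ of $\cR\inv\cR'$ such that $m\cdot m'=\delta_\gamma$. For letters of colour $l$ we have $\omega(r,u)=(\alpha_i,\alpha_l)=-\omega(r,v)$. Together with \eqref{delta}, this gives
\[
m'm=q^{k(\gamma+w_0\gamma)_i}\,mm',\qquad Br^k=q^{-k(\alpha_i,\wt m')}\,r^kB=q^{k(\gamma-w_0\gamma)_i+2k^2}\,r^kB .
\]
So moving $m\ox r^k$ from the right end to the left end produces the factor $q^{2k\gamma_i+2k^2}$. On the other hand $(H_it')^k=q^{2k^2}\bar H_i^{2k}r^k$, and $\bar H_i=q^{\gamma_i}$ at $\bar\xi=\gamma$. The two integrands agree.
\end{proof}

Exchanging $c_{ij}$ with $d_{n-i,n+1-j}$ in the equations that define $d(c,\gamma)$ replaces $\gamma$ by $-\gamma$. Hence $\cF$ is unchanged if we exchange $(\bu,\bar H)$ with $(\bv,H)$, relabel the colours by $i\mapsto n-i$, and replace $\gamma$ by $-\gamma$. So the first letter of $\bv$ can be rotated in the same way.

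\subsection{Unitarity}
Put $\varphi(x)=g(e^{2\pi bx})$, $c_b=\bi Q/2$ and $p_j=\frac1{2\pi\bi}\partial_{x_j}$. The Baxter operator is
\[
B_m(y)=\varphi(p_1+y)\prod_{j=2}^m\varphi(p_j+x_j-x_{j-1}+y)\,\varphi(p_j+y).
\]
Up to factors of modulus one that depend only on $s$, the $b$-Whittaker functions of \cite{KLS,SS2} are given by $\Psi_{s_1}=e^{2\pi\bi s_1x_1}$ and
\begin{equation}\label{whit}
\Psi_{s_1,\dots,s_n}=e^{\pi\bi c_b\sum_{j<n}(s_n-s_j)}\,B_{n-1}(c_b-s_n)\,\frac{e^{2\pi\bi s_nx_n}}{\varphi(x_n-x_{n-1})}\,\Psi_{s_1,\dots,s_{n-1}}.
\end{equation}

\begin{Thm}[{\cite[Theorem 1.1]{SS2}}]\label{SS}
The map $f\mapsto\int f\,\overline{\Psi_s}\,dx$ extends to a unitary operator from $L^2(\R^n)$ onto the $L^2$ space of a Weyl chamber in $\R^n$, with the measure $\prod_{j<l}4\sinh\pi b(s_j-s_l)\sinh\pi b\inv(s_j-s_l)\,ds$.
\end{Thm}

By \eqref{fact}, the corresponding measure on $\h_+$ is $d\mathfrak m(\gamma)=\prod_{\alpha>0}|\{(\gamma,\alpha)\}!|^2\,d\gamma$.

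\begin{Prop}\label{unitary}
For every system, the map $\psi^\Delta\mapsto\cF\psi$ extends to a unitary operator
\[
L^2(\h,d\xi;\cH_0)\to L^2(\h_+,d\mathfrak m;\cH_0).
\]
\end{Prop}
\begin{proof}
\emph{Step 1: reduction to one letter of each colour.} A move of Lemma \ref{moves} conjugates $\cG_\gamma$ by an operator $g(X)$, where $X$ commutes with all $\bar H_i$ and $H_i$. Such an operator acts unitarily on each fibre $\cH_0$. A rotation composes $\cF$ with the dilogarithm of an operator that commutes with all $\bar H_i/H_i$. This acts unitarily on $\psi^\Delta$. All these operators preserve $\cS$. So moves and rotations do not affect the truth of the statement.

Consider a word whose largest colour is $l$. The moves bring it to a word whose colours form a reduced expression, and then to one in which $l$ occurs exactly once. They do not change the set of colours. Apply this to $\bu$, and rotate until the letter of colour $n-1$ comes first. Apply it next to the rest of the word, so that the colour $n-2$ occurs once. The letters between these two commute with the first letter, so they can be rotated to the end. Continuing in this way, we reach $\bu=(u_{n-1},\dots,u_1)$, where $u_j$ has colour $j$. By symmetry we can also reach $\bv=(v_1,\dots,v_{n-1})$.

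\emph{Step 2: the kernel.} The commutator form of the monomials $u_j,v_j,\bar H_j,H_j$ is nondegenerate. So the system is unique up to a linear canonical transformation and a multiplicity space, and we may use the following model. Let $\xi^1,\dots,\xi^n$ be the standard coordinates of $\xi$. Let $T_j^k$ send the delta function at $\xi$ to the one at $\xi-k\alpha_j$, and define $\bar T_j$ likewise. Take $\cH_0=\mathbb C$ and
\[
u_j=\bar T_j\cdot q^{-\bar\xi^j},\qquad v_j=T_j\cdot q^{\xi^{j+1}}.
\]
Write $(\cF\psi)(\gamma)=\int\Xi_\gamma(\xi)\psi^\Delta(\xi)\,d\xi$. For the induction we allow $\gamma$ to have any coordinate sum, and let $\xi$ range over the hyperplane with the same sum.

Put $c_j=c_{jj}$ and $d_j=d_{j,j+1}$. We can move the factors $u_1^{(c_1)}\cdots u_{n-1}^{(c_{n-1})}$ and $v_{n-1}^{(d_{n-1})}\cdots v_1^{(d_1)}$ to the right end of the integrand of $\cG_\gamma$. What remains is the integrand for $n-1$, for the letters $u_2,\dots,u_{n-1}$ and $v_1,\dots,v_{n-2}$ and the weight $\gamma'=(\gamma^2,\dots,\gamma^n)$. So the factors on the right must send $(\xi,\xi)$ to a point of the form $\big((\gamma^1,\xi'),(\xi',\gamma^1)\big)$. With $c_n=d_0=0$, this means
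\begin{equation}\label{cd}
\xi^j=\gamma^1+c_j-d_{j-1},\qquad\xi'^j=\gamma^1+c_j-d_j .
\end{equation}
These factors produce the power of $q$ with exponent $-\sum c_j(\xi^j-c_j/2)+\sum d_j(\xi^{j+1}+d_j/2)$. By \eqref{cd}, the sum $\sum(d_j-c_j)=\sum_{j>1}(\gamma^1-\gamma^j)$ is constant. Hence, up to a factor of modulus one that depends only on $\gamma$,
\begin{equation}\label{Xi}
\Xi_\gamma(\xi)=\int\prod_{j=1}^{n-1}\frac{q^{-c_j^2/2-d_j^2/2+2d_jc_{j+1}}}{\{c_j\}!\,\{d_j\}!}\;\Xi_{\gamma'}(\xi')\,d\xi'.
\end{equation}

\emph{Step 3: comparison with \eqref{whit}.} Write \eqref{whit} in the momentum variables $\xi=-\bi p/b$, and put $\gamma=-\frac\bi b(s_n,\dots,s_1)$. Expand the factor containing $x_{j+1}-x_j$ by \eqref{FT}, with variable $d_j$. Its integrand adds $d_j\alpha_j$ to $\xi$. The factors are applied from right to left, so the momenta are again related by \eqref{cd}, and $p_j-s_n=\bi bc_j$ when $\varphi(p_j+c_b-s_n)$ is applied. Up to constants of modulus one, the contributions are
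\begin{align*}
\varphi(x_n-x_{n-1})\inv&:\quad q^{-d_{n-1}^2/2+\sigma d_{n-1}}/\{d_{n-1}\}!,\\
\varphi(p_j+c_b-s_n)&:\quad q^{-c_j^2/2-\sigma c_j}/\{c_j\}!,\\
\varphi(p_{j+1}+x_{j+1}-x_j+c_b-s_n)&:\quad q^{-d_j^2/2+\sigma d_j+2d_jc_{j+1}}/\{d_j\}!.
\end{align*}
The second line is the relation between $g$ and $S_b$, and the third uses $e^{2\pi bc_b}=q^{2\sigma}$. All poles are passed as in \eqref{fact}. The constant $q^{\sigma\sum(d_j-c_j)}$ cancels the prefactor in \eqref{whit}. What is left is exactly \eqref{Xi}.

By induction, $\Xi_\gamma$ is the Fourier transform of $\Psi_s$, up to a phase that depends only on $s$. The transform of Theorem \ref{SS} preserves the total momentum, and \eqref{Xi} is invariant under a common shift of all coordinates. So Theorem \ref{SS} holds on the hyperplane of total momentum zero. Its complex conjugate is the required statement.
\end{proof}

\subsection{Proof of Theorem \ref{split}}
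On $\cP_\lambda\ox\cP_\mu$, take the word $\bu$ of \eqref{words} on the first factor, and $\bv=1\ox\bff$. Take $H_i$ as in Lemma \ref{borel}, so that $\xi=\gamma(a')$. For every $\chi\in\h$, the operators $\bar H_i=q^{\chi_i}\kappa_i^2\ox1$ complete these data to a system. Put
\[
(\cV\psi)(\gamma)=\cE_\gamma\cG_\gamma\psi .
\]
The restriction of $(\cV\psi)(\gamma)$ to $\wt a=\gamma-\chi$ is $(\cF\psi)(\gamma)$ for this system.

\emph{Unitarity.} The diagonal of the system is the set $\wt a+\wt a'=\lambda+\mu-\chi$. Proposition \ref{unitary} holds for every $\chi$. Integrating over $\chi$, we see that $\cV$ is unitary for the measure $d\mathfrak m$.

The operator $\cI_\gamma\inv$ is the scalar $\prod_{\alpha>0}\{(\gamma,\alpha)\}!$ times a product of powers $\bff_j^k$ with $k\in\K$. This product maps the fibre $\xi=w_0\gamma$ of the second factor unitarily onto the fibre $\xi=\gamma$. Hence $\cC=\cI_\gamma\inv\cV W$ is unitary for Lebesgue measure.

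Since $\cI_\gamma$ acts on the second factor only, it remains to show that $\cV$ carries the operators of Lemma \ref{borel} to those of $\cP_\gamma$.

\emph{The generators $\be_i$ and $K_i$.} By Lemma \ref{comm}, $\be_i\ox1$ commutes with $\cG_\gamma$. By \eqref{delta}, the operator $\Delta K_i=H_i\kappa_i^{-2}$ satisfies $\cG_\gamma\Delta K_i=q^{(\gamma-w_0\gamma)_i}\Delta K_i\,\cG_\gamma$. After applying $\cE_\gamma$, it therefore becomes $q^{\gamma_i}\kappa_i^{-2}$, as required.

\emph{The generators $\bff_i$.} On the first factor, pass to the conjugate of chart (I) by $J$. There $\sL(\bt_i)$ and $\sR(\bt_i)$ become the monomials $A=\sL(\tau_{i1})$ and $C=\sR(\tau_{i1})$. The word $\bu$ becomes $(A\inv,\bu')$, where $\bu'$ has last letter $C\inv$. By Lemma \ref{borel} and \eqref{sum},
\[
W\Delta\bff_iW\inv=Y\,(H_i\inv A)\,Y\inv,\qquad Y=g(H_iA\inv\cdot\bv_i)\,g(H_i^2\,C/A).
\]
In the same chart, the generator $\bff_i$ of $\cP_\gamma$ is $Y_\gamma\,(q^{-\gamma_i}A)\,Y_\gamma\inv$, where $Y_\gamma=g(q^{2\gamma_i}C/A)$.

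Proposition \ref{rot} gives $\cF_\bu\circ g(H_iA\inv\cdot\bv_i)=\cF_{(\bu',t')}$ with $t'=A\inv\cdot\bar H_i^2$. The last two letters of $(\bu',t')$ both have colour $i$, and their ratio is $X=\bar H_i^2\,C/A$. By Lemma \ref{moves}(a),
\[
\cG_{\gamma,(\bu',t')}\,g(X)=g(X)\,\cG_{\gamma,\bu'}.
\]
In $\cF$, we have $\bar H_i=H_i$ on the input and $\bar H_i=q^{\gamma_i}$ on the output. Hence $\cF_\bu Y=Y_\gamma\cF_{\bu'}$ for every $\chi$. That is,
\begin{equation}\label{last}
\cV_\bu\,Y=Y_\gamma\,\cV_{\bu'}.
\end{equation}

Finally, for letters $u\in\bu'$ and $v\in\bv$ of colour $l$,
\[
\omega(H_i\inv A,\,u)=-(\alpha_i,\alpha_l),\qquad\omega(H_i\inv A,\,v)=(\alpha_i,\alpha_l).
\]
So by \eqref{delta}, for all $k\in\K$,
\[
\cE_\gamma\,\cG_{\gamma,\bu'}\,(H_i\inv A)^k=q^{-k(\gamma-w_0\gamma)_i}\,\cE_\gamma\,(H_i\inv A)^k\,\cG_{\gamma,\bu'}=(q^{-\gamma_i}A)^k\,\cE_\gamma\,\cG_{\gamma,\bu'}.
\]
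Together with \eqref{last}, this shows that $\cV$ carries the unitary group $(W\Delta\bff_iW\inv)^k$ to the group $\bff_i^k$ of $\cP_\gamma$. Hence it intertwines the two self-adjoint operators. \qed

\begin{Rem}
Without the normalizing factor $\cI_\gamma\inv$, the Plancherel measure is the Sklyanin measure $d\mathfrak m$, as in \cite{SS1}. For $n=2$ the decomposition is multiplicity free. So $\cC\inv$ then agrees with the transformation of \cite{Ip1} up to a function of $\gamma$ of constant modulus.
\end{Rem}

\section{Remarks on other types}\label{sec:rem}
The program of \cite{Ip1} was proposed for every simple Lie algebra, and we have not carried it out beyond type $A$. Two features of type $A$ were essential.

First, the words $\bt$ and $\bt'$ are related by a monomial transformation. This is why $\Theta_\nu$ has a single sum over $N$ indices. In general one expects them to be related by the twist map of \cite{BZ}, which is rational, and each mutation in a factorization of that map should add one summation.

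Second, Step 3 of Proposition \ref{unitary} uses the Plancherel theorem for the $q$-deformed Toda chain of type $A$. An extension of our argument would need the corresponding theorem for the other root systems, together with an explicit formula for its eigenfunctions.

\end{document}
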